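\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Failure of backward uniqueness]{Failure of backward uniqueness for smooth fully nonlinear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth, uniformly parabolic equation $u_t=F(D^2u)$ on the torus $\T^n$, $n\geq 19$, and two solutions with different smooth initial data that become equal in finite time. At that time they are $C^{1,\alpha}$, where $\alpha<1$ can be prescribed, and we show that they cannot be $C^2$.
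\end{abstract}
\maketitle

\section{Introduction}

Backward uniqueness for a parabolic equation is the statement that a solution is determined by its values at any later time. For linear equations with Lipschitz coefficients it goes back to Lions and Malgrange (\cite{LM}, see also \cite{AN}). It fails for H\"older coefficients, by an example of Miller (\cite{Mi}) which follows the elliptic example of Pli\'s (\cite{P}). The sharp modulus of continuity in time was found by Del Santo and Prizzi (\cite{DP}).

We study this property for the equation
\begin{equation}\label{Eq}
 u_t=F(D^2u)\quad\text{ on } \T^n=(\R/2\pi\mathbb{Z})^n,
\end{equation}
where $F$ is smooth and uniformly elliptic. Each continuous initial datum generates a unique viscosity solution for all time, and the question is whether this evolution is injective.

The answer is yes if $F$ is convex or concave (see \cite{K}), or if $n\leq 2$ (see \cite{A}). In those cases solutions are smooth for positive times, so the linear theory applies to their difference. For general $F$ solutions can be singular. Stationary examples are due to Nadirashvili and Vl\u{a}du\c{t} (\cite{NV1}, \cite{NV2}, \cite{NV3}, and \cite{NTV} with Tkachev), and Silvestre (\cite{Si}) gave a numerically verified parabolic example with an isolated singularity.

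Singularities do not necessarily destroy uniqueness properties. Armstrong and Silvestre (\cite{AS}) proved strong unique continuation for viscosity solutions of smooth nonconvex elliptic equations, and a space-like parabolic version appears in \cite{X}. These results compare a solution with the zero solution, and they work by showing that it is regular where the two meet. To our knowledge, backward uniqueness for two arbitrary solutions of (\ref{Eq}) has remained open. We show that it is false.

\begin{thm}\label{Main}
Let $n\geq 19$ and $0<\alpha<1$. There exist a uniformly elliptic $F\in C^\infty$, with bounded derivatives of every positive order, and viscosity solutions $u,v\in C^{1,\alpha}(\T^n\times[-1,1])$ of (\ref{Eq}) such that
$$u(\cdot,t)\not\equiv v(\cdot,t)\quad\text{ for all } t<0,\qquad u(\cdot,t)\equiv v(\cdot,t)\quad\text{ for all } t\geq 0.$$
The difference $u-v$ is smooth, and $u$ and $v$ are smooth outside
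$$\Sigma=\{x_1=\dots=x_{12}=0,\ t=0\}.$$
\end{thm}

In particular the two solutions are classical until they meet. We also prove that two solutions cannot meet for the first time in a $C^2$ function, so the regularity in the theorem is close to the best possible. We do not know what happens for $3\leq n\leq 18$, for real analytic $F$, or for $C^{1,1}$ solutions.

In the linear examples cited above, the coefficients oscillate in time throughout space, which passes the solution to higher and higher frequencies. Here the equation for $u-v$ has smooth coefficients outside $\Sigma$, a set of codimension $14$ in space-time. The main observation is that this small set is enough. A wave of high frequency in the directions along $\Sigma$ decays, at every point of the torus, at the rate given by the \emph{smallest} value of the diffusivity. It therefore suffices to vary the diffusivity in a shrinking neighborhood of $\Sigma$. If $D^2u$ tends to infinity there, a smooth $F$ can produce these variations.

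Section 2 contains notation and three preliminary lemmas. In Section 3 we state the key proposition, in which the equation may depend smoothly on position and time, and we deduce Theorem \ref{Main}. Section 4 proves the proposition, given a solution whose Hessian blows up at one point. That solution is built in Section 5. Section 6 shows that some loss of regularity is necessary.

\section{Preliminaries}

Let $\Sym_d$ be the space of real symmetric $d\times d$ matrices, with inner product $A:B=\tr(AB)$, and let $\lambda_{\max}(A)$ be the largest eigenvalue of $A$. A smooth function $F$ on $\Sym_d$ is uniformly elliptic if $\lambda I\leq DF\leq\Lambda I$ for some $0<\lambda\leq\Lambda$. We call a smooth function \emph{tame} if each of its derivatives of positive order is bounded. For a function of space and time, $D^2$ is the Hessian in space and $\partial^m$ is any space-time derivative of order $m$. Homogeneous always means positively homogeneous. The positive constants $c,C,C_m$ may change from line to line.

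We use the interior Schauder estimates (see \cite{K}) in the following scaled form.

\begin{lem}\label{Schauder}
Let $r\leq 1$ and suppose that $b_t=a:D^2b+Vb$ in $Q=B_r\times(-r^2,0]$, where $a$ is uniformly elliptic and $|\partial^ma|+r^2|\partial^mV|\leq C_mr^{-m}$ for all $m\geq 0$. Then
$$|\partial^mb(0,0)|\leq C_m'\,r^{-2m}\sup_Q|b|,$$
with $C_m'$ independent of $r$ and $b$.
\end{lem}

The next lemma produces an equation from a cone of matrices with indefinite differences. It is a form of the criterion of Nadirashvili and Vl\u{a}du\c{t} (\cite{NV1}). We give the proof because we need bounds on all derivatives. The infimum formula in it is also used in \cite{C}.

\begin{lem}\label{Cone}
Let $\cH:\R^k\setminus\{0\}\to\Sym_d$ be smooth and homogeneous of degree one, and assume that
\begin{equation}\label{Hyp}
 \lambda_{\max}(\cH(y)-\cH(y'))\geq c|y-y'|\quad\text{ for all } y,y'\neq 0.
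\end{equation}
Then:
\begin{enumerate}
 \item There is a smooth map $\Pi:\Sym_d\setminus\{0\}\to\R^k$, homogeneous of degree one, with $\Pi(\cH(y))=y$.
 \item There is a tame, uniformly elliptic function on $\Sym_d$ that vanishes on the set $\mathcal{M}=\cH(\{|y|\geq 1\})$.
\end{enumerate}
\end{lem}

\begin{proof}
By homogeneity and (\ref{Hyp}), $\cH$ is a smooth bi-Lipschitz embedding. Its image is a cone, which meets the unit sphere in a compact submanifold. Extend $\cH^{-1}$ smoothly from this submanifold to the sphere, and then by homogeneity. This gives (1).

Let $T_y$ be the range of $D\cH(y)$. By (\ref{Hyp}), the subspace $T_y$ contains no nonzero semidefinite matrix. By separation, some positive definite matrix is orthogonal to $T_y$. Its projection to $T_{y'}^\perp$ is still positive definite for $y'$ near $y$. A partition of unity on the sphere thus gives a smooth positive definite field $a(y)\perp T_y$, homogeneous of degree zero. Where $\Pi A\neq0$, set
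$$g(A)=a(\Pi A):(A-\cH(\Pi A)).$$
At $\cH(y)$ we have $g=0$ and $Dg=a(y)$. Let $\mathcal{M}_\delta$ be the open $\delta$-neighborhood of $\mathcal{M}$. Since $g$ is homogeneous of degree one, it is tame and uniformly elliptic on $\mathcal{M}_{2\delta_0}$ for some $\delta_0>0$.

Let $\mathcal{P}(A)=\sup\{b:A\ :\ K^{-1}I\leq b\leq KI\}$. We claim that for $\delta<\delta_0$ small and $K$ large,
\begin{equation}\label{Pucci}
 g(A)-g(A')\leq\mathcal{P}(A-A')\quad\text{ for } A,A'\in\mathcal{M}_\delta.
\end{equation}
If $|A-A'|\leq\delta_0$, the segment joining $A$ and $A'$ lies in $\mathcal{M}_{2\delta_0}$, and we integrate $Dg$ along it. If $|A-A'|>\delta_0$, then
$$\lambda_{\max}(A-A')\geq c|A-A'|-C\delta\geq \tfrac c2|A-A'|.$$
In this case $\mathcal{P}(A-A')\geq\delta_0$ for $K$ large, while $|g|\leq C\delta$ on $\mathcal{M}_\delta$. This proves the claim.

Since $\mathcal{P}$ is subadditive, (\ref{Pucci}) shows that
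$$g_1(A)=\inf_{A'\in\mathcal{M}_\delta}\big(g(A')+\mathcal{P}(A-A')\big)$$
is a finite extension of $g|_{\mathcal{M}_\delta}$ and satisfies (\ref{Pucci}) on all of $\Sym_d$. Its mollification $g_{1,\epsilon}$ at scale $\epsilon$ is tame, with $K^{-1}I\leq Dg_{1,\epsilon}\leq KI$ and $|g_{1,\epsilon}-g_1|\leq C\epsilon$. Take a tame cutoff $0\leq\omega\leq1$ that equals $1$ on $\mathcal{M}$ and is supported in $\mathcal{M}_\delta$. The function $\omega g+(1-\omega)g_{1,\epsilon}$ is tame and vanishes on $\mathcal{M}$. Its gradient is
$$\omega Dg+(1-\omega)Dg_{1,\epsilon}+O(\epsilon),$$
so it is uniformly elliptic for $\epsilon$ small.
\end{proof}

The last lemma allows us to recover position and time from three rows of a Hessian. Write points of $\T^{19}$ as $\mathbf{x}=(Z,z)\in\T^{16}\times\T^3$. Let $\mathcal{R}\subset\Sym_{19}$ consist of the matrices whose upper left $16\times16$ block vanishes, so that $\dim\mathcal{R}=54$. Let $\Phi[h]$ be the orthogonal projection of $D^2h$ to $\mathcal{R}$.

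\begin{lem}\label{Embedding}
There exist a smooth function $H$ on $\T^{19}\times\R$ with $H_t=\Delta_zH$, and $t_1>0$, such that $\Phi[H]$ is an embedding of $\T^{19}\times[-2t_1,2t_1]$ into $\mathcal{R}$.
\end{lem}

\begin{proof}
Let $\mathcal{V}$ be the space of trigonometric polynomials of degree at most $4$ in each variable. Polynomials in the functions $\sin(\,\cdot_i-\mathbf{x}_i)$ realize every $4$-jet at $\mathbf{x}$. If $\mathbf{x}_i\neq\mathbf{x}_i'$, we can multiply the quadratic ones by $(1-\cos(\,\cdot_i-\mathbf{x}_i'))^2$. Hence $\mathcal{V}$ realizes every $2$-jet at $\mathbf{x}$ together with the zero $2$-jet at $\mathbf{x}'$. It follows that each of the linear maps
\begin{align*}
 h&\mapsto\Phi[h](\mathbf{x})-\Phi[h](\mathbf{x}'), && \mathbf{x}\neq\mathbf{x}',\\
 h&\mapsto\Phi[\xi\cdot\nabla h+\sigma\Delta_zh](\mathbf{x}), && (\xi,\sigma)\in S^{19}\subset\R^{19}\times\R,
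\end{align*}
sends $\mathcal{V}$ onto $\mathcal{R}$. For the second map we use that a nonzero operator with constant coefficients is surjective on polynomials.

Each family is parametrized by a manifold of dimension $38$. So the pairs consisting of a parameter and an element of the corresponding kernel form a manifold of dimension $\dim\mathcal{V}+38-54$, whose projection to $\mathcal{V}$ has measure zero. Choose $h$ outside both projections and let $H=e^{t\Delta_z}h$. Then $\Phi[H]$ is injective on $\{t=0\}$, and its space-time differential is injective at each point of this set. By compactness it is an embedding near $\{t=0\}$.
\end{proof}

\section{The Key Proposition and Proof of Theorem \ref{Main}}

The key proposition gives the example for an equation that depends on position and time. This dependence is smooth across the time at which the solutions meet. We continue to write $\Sigma$ for the set where $t$ and the first twelve coordinates vanish.

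\begin{prop}\label{Key}
Let $0<\alpha<1$. There exist $t_0>0$, a tame function $G(M,Z,t)$ on $\Sym_{16}\times\T^{16}\times[-t_0,t_0]$ that is uniformly elliptic in $M$, and functions $u,v\in C^{1,\alpha}(\T^{16}\times[-t_0,t_0])$ such that:
\begin{enumerate}
 \item Outside $\Sigma$, both $u$ and $v$ are smooth solutions of $u_t=G(D^2u,Z,t)$.
 \item The difference $v-u$ is smooth, and $(v-u)(\cdot,t)\equiv0$ if and only if $t\geq0$.
\end{enumerate}
\end{prop}

We prove the proposition in Section 4. To pass to Theorem \ref{Main} we add the function $H$ of Lemma \ref{Embedding} to both solutions, so that the Hessian determines $Z$ and $t$.

\begin{proof}[\textbf{Proof of Theorem \ref{Main}}]
By the tubular neighborhood theorem, the inverse of $\Phi[H]$ extends to a smooth map
$$R\mapsto(Z(R),z(R),t(R))\in\T^{19}\times(-2t_1,2t_1)$$
on a neighborhood in $\mathcal{R}$ of the compact set $\mathcal{K}=\Phi[H](\T^{19}\times[-t_1,t_1])$. Let $0\leq\omega\leq1$ be a cutoff, compactly supported in this neighborhood and equal to $1$ on $\mathcal{K}$. For $0<\epsilon<\min\{1,t_0/(2t_1)\}$ define
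\begin{align*}
 B(R)&=\omega(R)\,(D_Z^2H)(Z(R),z(R),t(R)),\\
 \hat G(M,R)&=G(M,0,0)+\omega(R)\big(G(M,Z(R),\epsilon t(R))-G(M,0,0)\big).
\end{align*}
The difference in the last bracket is bounded, because $G$ is tame. Hence $\hat G$ is tame and uniformly elliptic in $M$, with bounds independent of $\epsilon$.

Identify a matrix in $\Sym_{19}$ with the pair $(M,R)\in\Sym_{16}\times\mathcal{R}$ and set
$$F(M,R)=\tr R+\epsilon\,\hat G(M-B(R),R).$$
This function is tame. For $(\xi,\eta)\in\R^{16}\times\R^3$ and $\epsilon$ small,
\begin{align*}
 DF:\big((\xi,\eta)\otimes(\xi,\eta)\big)&\geq|\eta|^2+\epsilon\lambda|\xi|^2-C\epsilon(|\xi||\eta|+|\eta|^2)\\
 &\geq\tfrac12(|\eta|^2+\epsilon\lambda|\xi|^2).
\end{align*}
Fix such an $\epsilon$. Then $F$ is uniformly elliptic.

For $|t|\leq t_1$ let
$$\bar u=H(Z,z,t)+u(Z,\epsilon t),\qquad \bar v=H(Z,z,t)+v(Z,\epsilon t).$$
The Hessian of $\bar u$ has components $R=\Phi[H]$ and $M=B(R)+D^2u$. Thus, outside $\Sigma$,
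$$F(D^2\bar u)=\Delta_zH+\epsilon\,G(D^2u,Z,\epsilon t)=\bar u_t,$$
and the same holds for $\bar v$.

It remains to check the equation on $\Sigma$. Suppose that $\varphi$ is smooth and $\bar u-\varphi$ has a strict local maximum at a point of $\Sigma$. As $\delta\to0^+$, the functions $\bar u-\varphi-\delta/|t|$ have local maxima in $\{t<0\}$ that converge to this point. At these maxima,
$$\varphi_t\leq\bar u_t=F(D^2\bar u)\leq F(D^2\varphi).$$
In the limit we obtain the subsolution inequality. The supersolution inequality and the argument for $\bar v$ are the same.

Finally, replacing $t$ by $t_1t$ and $F$ by $t_1F$ makes the time interval $[-1,1]$. For $n>19$ we take the solutions independent of the new variables, and add to $F$ the trace of the new diagonal block.
\end{proof}

\section{Decay Driven by a Shrinking Ball}

Here we prove Proposition \ref{Key}. Write $X=(x,t)\in\T^{12}\times[-1,1]$, where $x$ is represented in $[-\pi,\pi)^{12}$. The first of our two solutions is given by the following lemma, whose proof is postponed to Section 5. Its third conclusion says that a coefficient may oscillate at every scale near the origin and still be a smooth function of the Hessian.

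\begin{lem}\label{Base}
Let $0<\alpha<1$. There exist a tame, uniformly elliptic $F_0$ on $\Sym_{12}$, a smooth function $f(X)$, a number $r_0\in(0,1)$, and $u\in C^{1,\alpha}(\T^{12}\times[-1,1])$, smooth for $X\neq0$, such that:
\begin{enumerate}
 \item $u_t=F_0(D^2u)+f$ for $X\neq0$.
 \item $|\partial^mD^2u|\leq C_m|t|^{-2m}$ for all $m\geq1$.
 \item Suppose that $q$ is smooth for $X\neq0$, vanishes for $|X|\geq r_0$, and satisfies $|\partial^mq|\leq C_m|X|^{-m}$ for all $m\geq0$. Then $q=\tilde q(D^2u)$ for a tame function $\tilde q$ on $\Sym_{12}$ with values in the range of $q$.
\end{enumerate}
\end{lem}

Let $a=DF_0(D^2u)$ and $L=a:D_x^2$. By the chain rule,
\begin{equation}\label{Coeff}
 |\partial^ma|\leq C_m|t|^{-2m}\quad\text{ for all } m\geq 0.
\end{equation}

We next choose frequencies and amplitudes. For $t<0$ put $\tau=-t$ and $s=\log(1/\tau)$. Fix a large integer $j_0$. For $j\geq j_0$ let $I_j$ be the time interval on which $|s-j|\leq1$, and define
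$$k_j=\lceil4e^{2j+2}\rceil,\qquad \Gamma_j(t)=\tau^{-3}\big(2-\cos\pi(s-j)\big),\qquad \mu_j(t)=k_j^{-2}\,\Gamma_j'(t).$$
All constants below are independent of $j$. On $I_j$ the frequency $k_j$ is comparable to $\tau^{-2}$. Moreover
$$\tau^4\,\Gamma_j'=6-3\cos\pi(s-j)+\pi\sin\pi(s-j)\in[1,11],$$
so $\mu_*\leq\mu_j\leq1$ on $I_j$ for some $\mu_*>0$.

Take a cutoff $0\leq\psi\leq1$ that equals $1$ on $B_1$ and is supported in $B_2$. On $\T^{12}\times I_j$ let
$$q_j(x,t)=\psi(x/\tau)\,(1-\mu_j(t)).$$
The diffusivity seen by the $j$th wave will be $1-q_j$. It lies between $\mu_j$ and $1$, and it equals $\mu_j$ for $|x|\leq\tau$. Let $T_j$ be the left endpoint of $I_j$, and let $b_j$ solve
\begin{equation}\label{Mode}
 \partial_tb_j=Lb_j-k_j^2(1-q_j)b_j\quad\text{ in }\T^{12}\times I_j,\qquad b_j(\cdot,T_j)=e^{-\Gamma_j(T_j)}.
\end{equation}
The second lemma shows that the ball $\{|x|\leq\tau\}$ sets the size of $b_j$ on the whole torus. The error $\tau^{-2}$ in the exponent is much smaller than $\Gamma_j\geq\tau^{-3}$.

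\begin{lem}\label{Amplitude}
On $\T^{12}\times I_j$ we have
$$e^{-\Gamma_j-C\tau^{-2}}\leq b_j\leq e^{-\Gamma_j}.$$
If in addition $|s-j|\leq5/6$, then $|\partial^mb_j|\leq C_m\tau^{-4m}e^{-\Gamma_j}$ for all $m$.
\end{lem}

With these lemmas in hand, we switch each wave on and off while a neighboring wave is much larger, as in \cite{P} and \cite{Mi}.

\begin{proof}[\textbf{Proof of Proposition \ref{Key}}]
Write $Z=(x,\zeta^0,\zeta^1)\in\T^{12}\times\T^2\times\T^2$, and regard the function $u$ of Lemma \ref{Base} as a function of $(Z,t)$. For $M\in\Sym_{16}$ let $A,N_0,N_1$ be the three corresponding diagonal blocks. Define
$$\ell(N)=N_{11}-N_{12}+N_{22},\qquad \Theta(\zeta)=\cos\zeta_1+\cos\zeta_2+\cos(\zeta_1+\zeta_2).$$
The linear function $\ell$ is uniformly elliptic on $\Sym_2$, and
\begin{equation}\label{Theta}
 \ell(D^2\Theta)=-\Theta,\qquad |D^2\Theta|\geq c.
\end{equation}
Indeed, $D^2\Theta=0$ would force all three cosines to vanish, whereas $\cos\zeta_1=\cos\zeta_2=0$ implies $\cos(\zeta_1+\zeta_2)=\pm1$.

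\textbf{Step 1:} We build the diffusivities into the equation. Let $0\leq\tilde\chi\leq1$ be a cutoff that equals $1$ on $[-5/6,5/6]$ and is supported in $(-1,1)$. For $\nu=0,1$ let
$$Q_\nu=\sum_{j\geq j_0,\ j\equiv\nu\ (\mathrm{mod}\ 2)}\tilde\chi(s-j)\,q_j\quad\text{ for }t<0,\qquad Q_\nu=0\quad\text{ for } t\geq0.$$
The terms have disjoint supports, which lie in the cone $\{|x|\leq2\tau\}$. Hence $0\leq Q_\nu\leq1-\mu_*$, and for $j_0$ large $Q_\nu$ satisfies the hypotheses of Lemma \ref{Base}(3). We obtain tame functions $0\leq\tilde Q_\nu\leq1-\mu_*$ with $\tilde Q_\nu(D_x^2u)=Q_\nu$.

Let $\theta$ be a tame function on $\R$ with $\theta(r)=r$ near $0$, $0\leq\theta'\leq1$ and $|\theta|\leq\epsilon$. Set
$$G_0(M)=F_0(A)+\sum_{\nu}\Big(\ell(N_\nu)-\tilde Q_\nu(A)\,\theta(\ell(N_\nu))\Big).$$
Then $G_0$ is tame and its gradient is block diagonal. The first block is $DF_0+O(\epsilon)$, and the others are $(1-\tilde Q_\nu\theta')D\ell$. So $G_0$ is uniformly elliptic once we fix $\epsilon$ small. We have $u_t=G_0(D^2u)+f$ outside $\Sigma$, and the linearized operator at $u$ is
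\begin{equation}\label{Lin}
 DG_0(D^2u):D^2w=Lw+\sum_\nu(1-Q_\nu)\,\ell(D^2_{\zeta^\nu}w).
\end{equation}

\textbf{Step 2:} We construct an approximate second solution. Let $\chi$ be a cutoff that equals $1$ on $[-2/3,2/3]$ and is supported in $(-5/6,5/6)$. Put $\chi_j(t)=\chi(s-j)$, and put $\Theta_j=\Theta(k_j\zeta^\nu)$, where $\nu$ is the parity of $j$. Define
$$w=\sum_{j\geq j_0}\chi_j\,b_j\,\Theta_j\quad\text{ for } t<0,\qquad w=0\quad\text{ for } t\geq 0.$$
The estimates that follow are for $-e^{-j_0}\leq t<0$. Let
$$\Gamma=\tau^{-3}(2-|\cos\pi s|),$$
so that $\tau^{-3}\leq\Gamma\leq\Gamma_j$ for all $j$. At most two terms of the sum are nonzero at any time, and Lemma \ref{Amplitude} gives
\begin{equation}\label{Upper}
 |\partial^mw|\leq C_m\tau^{-C_m}e^{-\Gamma}.
\end{equation}
In particular $w$ is smooth across $t=0$.

Let $W_\nu=D^2_{\zeta^\nu}w$ and $W=(W_0,W_1)$. If $i$ is an integer nearest to $s$, then $\chi_i=1$ and $\Gamma_i=\Gamma$, and no other term of the same parity is present. By (\ref{Theta}) and Lemma \ref{Amplitude},
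\begin{equation}\label{Lower}
 |W|\geq ck_i^2b_i\geq c\,e^{-\Gamma-C\tau^{-2}}.
\end{equation}
In particular $w(\cdot,t)\not\equiv0$.

Now consider the error
$$\mathcal{E}=w_t-G_0(D^2u+D^2w)+G_0(D^2u).$$
On the support of $\chi_j$ we have $Q_\nu=q_j$, where $\nu$ is the parity of $j$. Hence (\ref{Mode}), (\ref{Theta}), (\ref{Lin}) and Taylor's formula give
$$\mathcal{E}=\sum_j\chi_j'\,b_j\,\Theta_j-\int_0^1(1-r)\,D^2G_0(D^2u+rD^2w)[D^2w,D^2w]\,dr.$$
On the support of $\chi_j'$ we have $\cos\pi(s-j)\leq-1/2$, so $\Gamma_j\geq\Gamma+\tau^{-3}$. The integral is quadratic in $D^2w$, and $2\Gamma\geq\Gamma+\tau^{-3}$. Using Lemma \ref{Amplitude}, Lemma \ref{Base}(2), (\ref{Upper}) and the tameness of $G_0$, we find
\begin{equation}\label{Error}
 |\partial^m\mathcal{E}|\leq C_m\tau^{-C_m}e^{-\Gamma-\tau^{-3}}.
\end{equation}

\textbf{Step 3:} We absorb the error. Define the matrix fields
$$K_\nu(Z,t)=\mathcal{E}\,\frac{W_\nu}{|W|^2}\quad\text{ for } t<0,\qquad K_\nu=0\quad\text{ for } t\geq0,$$
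so that $\sum_\nu K_\nu:W_\nu=\mathcal{E}$. The derivatives of order $l$ of the map $W\mapsto W_\nu/|W|^2$ are bounded by $C_l|W|^{-1-l}$. By (\ref{Upper}), (\ref{Lower}) and the chain rule,
$$\big|\partial^m(W_\nu/|W|^2)\big|\leq C_m\tau^{-C_m}e^{\Gamma+C_m\tau^{-2}}.$$
Together with (\ref{Error}) this yields
$$|\partial^mK_\nu|\leq C_m\tau^{-C_m}e^{-\tau^{-3}+C_m\tau^{-2}}.$$
The right side tends to zero with $\tau$ for every $m$. Thus $K_\nu$ is smooth across $t=0$.

Let $\Xi:\Sym_2\to\Sym_2$ be smooth and compactly supported, with $\Xi(N)=N$ for $|N|\leq1$. Define
$$G(M,Z,t)=G_0(M)+f(x,t)+\sum_\nu K_\nu(Z,t):\Xi(N_\nu).$$
Choose $t_0<e^{-j_0}$ so small that, for $|t|\leq t_0$, we have $|W|\leq1$ and $G$ is uniformly elliptic in $M$. The function $G$ is tame. The last sum vanishes at $M=D^2u$ and equals $\mathcal{E}$ at $M=D^2u+D^2w$. Therefore $u$ and $v=u+w$ both solve the equation outside $\Sigma$.
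\end{proof}

It remains to estimate the amplitudes.

\begin{proof}[\textbf{Proof of Lemma \ref{Amplitude}}]
Since $1-q_j\geq\mu_j$, the function $e^{-\Gamma_j}$ is a supersolution of (\ref{Mode}). The maximum principle gives $0<b_j\leq e^{-\Gamma_j}$.

For the lower bound we lift the equation to $\R^{12}$. Write $k=k_j$ and $\rho=e^{-j-1}$. Then $\rho\leq\tau$ on $I_j$, and $|I_j|\leq e^2\rho$. Let $h(x)=(|x|^2+\rho^2)^{1/2}$ and
$$\underline b=\exp\Big(-\Gamma_j(t)-C_1k\,h(x)-C_2k\,\frac{t-T_j}{\rho}\Big).$$
We compute
\begin{align*}
 \underline b^{-1}\big(\partial_t-L+k^2(1-q_j)\big)\underline b
 &=k^2\big(1-q_j-\mu_j-C_1^2\,a\nabla h\cdot\nabla h\big)\\
 &\quad+k\big(C_1\,a:D^2h-C_2/\rho\big).
\end{align*}
For $|x|\leq\rho$ we have $1-q_j-\mu_j=0$. For $|x|\geq\rho$ we have $1-q_j-\mu_j\leq1$ and $|\nabla h|^2\geq1/2$. So the first bracket is nonpositive if $C_1$ is large in terms of the ellipticity of $a$. Since $D^2h\leq\rho^{-1}I$, the second bracket is nonpositive if $C_2=C_1\sup\tr a$.

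Thus $\underline b$ is a subsolution. It lies below $b_j$ at time $T_j$ and tends to zero as $|x|\to\infty$, so $\underline b\leq b_j$. On a fundamental domain $h\leq C$, and we conclude that
$$b_j\geq e^{-\Gamma_j-Ck}\geq e^{-\Gamma_j-C\tau^{-2}}.$$

For the derivatives we apply Lemma \ref{Schauder} with $r=1/k$. Its hypotheses follow from (\ref{Coeff}) and the bound $|\partial^mq_j|\leq C_m\tau^{-m}$. If $|s-j|\leq5/6$ and $j_0$ is large, then $[t-k^{-2},t]\subset I_j$. On this interval $\Gamma_j$ varies by at most $1$, which gives the stated estimate.
\end{proof}

\section{A Hessian That Blows Up at One Point}

In this section we prove Lemma \ref{Base}. There are three steps:
\begin{enumerate}
 \item We find a function $U(x,t)$, homogeneous of degree $1+\alpha$, whose Hessians in $x$ have uniformly indefinite differences.
 \item We use Lemma \ref{Cone} to obtain an equation for $U$ near the origin.
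 \item We cut $U$ off to make it periodic.
\end{enumerate}
The function $U$ is a Cartan cubic divided by a power of the norm. Functions of this kind give the elliptic examples in \cite{NTV} and \cite{NV3}, and restriction to subspaces is used in \cite{NV2}. We take the quaternionic cubic, which leaves enough room to treat one coordinate as time.

\vspace{3mm}
\textbf{Construction of $U$:}
Let $\mathcal{J}$ be the $14$-dimensional real space of traceless Hermitian $3\times3$ matrices over the quaternions, with inner product $\langle X,Y\rangle=\Real\tr(XY)$. Recall that $\Real\tr(XY)=\Real\tr(YX)$ for all quaternionic matrices, and that a Hermitian one is unitarily conjugate to a real diagonal matrix. Set $\gamma=2-\alpha$ and
$$P(X)=\tfrac13\Real\tr X^3,\qquad p(X)=\frac{P(X)}{|X|^2},\qquad U(X)=\frac{P(X)}{|X|^\gamma}.$$

Let $E\in\mathcal{J}$ have eigenvalues $e_1\geq e_2\geq e_3$. They sum to zero, so $e_3\leq-|E|/\sqrt6$. We claim that
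\begin{equation}\label{Slope}
 Dp(X)E\leq\tfrac12|e_3|\quad\text{ for all } X\neq0.
\end{equation}
By homogeneity assume that $|X|=1$. Diagonalizing $X$ shows that $X^3=\frac12X+P(X)I$. Hence the positive semidefinite matrix
$$S=(I-2X^2)^2=I-2X^2+4P(X)X$$
has trace $1$, and
$$Dp(X)E=\langle X^2-2P(X)X,E\rangle=-\tfrac12\langle S,E\rangle\leq-\tfrac12e_3.$$
This is (\ref{Slope}).

In a basis in which $E=\mathrm{diag}(e_1,e_2,e_3)$, let $\mathcal{J}_E\subset\mathcal{J}$ be the $5$-dimensional subspace of matrices supported in the upper left $2\times2$ block. Each $Y\in\mathcal{J}_E$ satisfies $Y^2=\frac12|Y|^2\,\mathrm{diag}(1,1,0)$. Therefore
\begin{equation}\label{Block}
 D^2P(E)[Y,Y]=2\Real\tr(EY^2)=|e_3|\,|Y|^2\quad\text{ for } Y\in\mathcal{J}_E.
\end{equation}

Now fix any $13$-dimensional subspace of $\mathcal{J}$, with orthonormal coordinates $X=(x,t)\in\R^{12}\times\R$, and restrict $U$ to it. Since $\gamma>1$, the map
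$$y=|X|^{-\gamma}X$$
is a diffeomorphism of $\R^{13}\setminus\{0\}$ that takes $\{0<|X|\leq1\}$ to $\{|y|\geq1\}$. Define
$$\cH(y)=D_x^2U(X)\in\Sym_{12}.$$
Both $y$ and $D_x^2U$ are homogeneous of degree $1-\gamma$ in $X$, so $\cH$ is homogeneous of degree one. For a unit vector $Y\in\R^{12}\times\{0\}$ orthogonal to $y$, differentiating $U$ gives
\begin{equation}\label{Tangential}
 \cH(y)[Y,Y]=D^2P(y)[Y,Y]-\gamma\,p(y).
\end{equation}

We verify (\ref{Hyp}). Given $y\neq y'$, let $E=y-y'$. The conditions $Y\in\R^{12}\times\{0\}$, $Y\perp y$ and $Y\perp y'$ amount to four linear equations on $\mathcal{J}$. They are therefore satisfied by some unit vector $Y\in\mathcal{J}_E$. Integrating (\ref{Slope}) along the segment from $y'$ to $y$ gives $p(y)-p(y')\leq|e_3|/2$. Since $D^2P(y)$ is linear in $y$, (\ref{Block}) and (\ref{Tangential}) yield
$$(\cH(y)-\cH(y'))[Y,Y]\geq\Big(1-\frac\gamma2\Big)|e_3|\geq\frac{\alpha}{2\sqrt6}\,|y-y'|.$$

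\vspace{3mm}
\textbf{Construction of $F_0$:}
Lemma \ref{Cone} provides the map $\Pi$, and a tame, uniformly elliptic $F_1$ with $F_1(D_x^2U)=0$ for $0<|X|\leq1$. Set $\Pi(0)=0$. Note that $|\Pi A|\leq C|A|$, and that $\Pi$ is tame outside any neighborhood of the origin. Hence $\phi\circ\Pi$ is tame whenever $\phi$ is a tame function on $\R^{13}$ that vanishes near the origin.

As a function of $y$, the derivative $U_t$ is homogeneous of degree $\alpha/(1-\gamma)<0$. So it agrees on $\{|y|\geq1\}$ with such a function $\phi$. Let
$$F_0=C_0F_1+\phi\circ\Pi.$$
For $C_0$ large, $F_0$ is tame and uniformly elliptic, and
\begin{equation}\label{LocalEq}
 U_t=F_0(D_x^2U)\quad\text{ for } 0<|X|\leq1.
\end{equation}

\begin{rem}
This step needs $\alpha<1$, and the operator $F_0$ is not homogeneous. For $\alpha=1$ the Hessian is constant along rays while $U_t$ is not, so (\ref{LocalEq}) is impossible. Compare the obstruction found in \cite{Si}.
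\end{rem}

\textbf{Construction of $u$:}
Let $u=\psi(x)U(x,t)$, extended periodically in $x$, with $\psi$ as in Section 4. Since $U$ is homogeneous of degree $1+\alpha$, we have $u\in C^{1,\alpha}$, and for $m\geq1$
$$|\partial^mD^2u|\leq C_m|X|^{\alpha-1-m}\leq C_m|t|^{-2m}.$$
By (\ref{LocalEq}), the function $f=u_t-F_0(D^2u)$ vanishes for $0<|X|<1$, so it extends smoothly to the origin. This proves parts (1) and (2) of Lemma \ref{Base}.

For part (3), observe that $D^2u$ is bounded on $\{|X|\geq1\}$. Choose $r_0<1$ so small that
$$|\Pi(D^2u)|\leq r_0^{1-\gamma}\quad\text{ on } \{|X|\geq1\}.$$
Given $q$, let $\hat q(y)=q(X(y))$ for $|y|\geq r_0^{1-\gamma}$, and let $\hat q=0$ otherwise. By homogeneity $|D_y^mX|\leq C_m|X||y|^{-m}$, so $|D^m\hat q|\leq C_m|y|^{-m}$. Thus $\hat q$ is tame and vanishes near the origin. It follows that $\tilde q=\hat q\circ\Pi$ is tame, and its values lie in the range of $q$. For $0<|X|<1$ we have $\Pi(D^2u)=y$, so $\tilde q(D^2u)=q$. For $|X|\geq1$ both sides vanish. This completes the proof of Lemma \ref{Base}, and with it the proof of Theorem \ref{Main}.

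\section{Necessity of the Singularity}

We conclude by showing that the common value of the two solutions at $t=0$ in Theorem \ref{Main} cannot be $C^2$. The argument follows the strategy of \cite{AS}. It uses three known facts, in which $F$ is tame and uniformly elliptic.
\begin{enumerate}
 \item[(a)] A viscosity solution of (\ref{Eq}) has a continuous time derivative in the interior. This comes from the Krylov--Safonov estimate for difference quotients (see \cite{WL}).
 \item[(b)] If $F(0)=0$, there is $\delta>0$ such that every viscosity solution in $B_1\times(-1,0]$ with $|u|\leq\delta$ has H\"older continuous $D^2u$ and $u_t$ in $B_{1/2}\times(-1/4,0]$. This is the parabolic version (\cite{WY}) of Savin's theorem (\cite{Sa}). By Schauder theory $u$ is then smooth there.
 \item[(c)] A smooth solution of a linear uniformly parabolic equation $w_t=a:D^2w$ on $\T^n\times[-\delta,0]$, with smooth coefficients, vanishes identically if it vanishes at $t=0$ (\cite{LM}, \cite{AN}).
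\end{enumerate}

\begin{prop}
Let $F$ be tame and uniformly elliptic, and let $u,v$ be viscosity solutions of (\ref{Eq}) on $\T^n\times(-1,1)$. If $u(\cdot,0)=v(\cdot,0)\in C^2(\T^n)$, then $u\equiv v$ on $\T^n\times[-\delta,0]$ for some $\delta>0$.
\end{prop}

\begin{proof}
Fix $x_0$. Let $Q$ be the second order Taylor polynomial of $u(\cdot,0)$ at $x_0$, plus the term $t\,u_t(x_0,0)$. By (a), the functions
$$u_r(x,t)=r^{-2}(u-Q)(x_0+rx,r^2t)$$
tend to zero locally uniformly as $r\to0$. They solve
$$\partial_tu_r=F(D^2Q+D^2u_r)-Q_t.$$
By stability of viscosity solutions, $F(D^2Q)=Q_t$. So (b) applies to $u_r$ for $r$ small. By compactness, $u$ is smooth on $\T^n\times[-\delta,0]$ for some $\delta>0$, and the same is true of $v$. Their difference solves a linear equation with the smooth coefficients
$$a=\int_0^1DF\big(rD^2u+(1-r)D^2v\big)\,dr,$$
and the conclusion follows from (c).
\end{proof}

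\end{document}
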